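\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}

\title[Inviscid limits with shocks of arbitrary amplitude]{Uniqueness and stability of Riemann solutions and piecewise Lipschitz flows of arbitrary amplitude in the class of inviscid limits of Navier--Stokes systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Riemann solution without vacuum of the isentropic Euler system is stable and unique among the vanishing viscosity limits of the barotropic Navier--Stokes system. Neither the waves nor the perturbations are assumed small. We also show that the Navier--Stokes solutions converge to any piecewise Lipschitz entropy solution, whose shocks may be strong, curved and interacting. The viscosity may be any power of the density with exponent in $[0,2\gamma-1]$, or may follow Sutherland's law. We start from the weighted relative entropy that Mei and Yuan introduced for a single shock. Instead of minimizing it over the positions of the pressure levels, we move each level by an explicit differential equation. This gives a pointwise inequality, which can be localized around each wave.
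\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider the barotropic Navier--Stokes system on the line, written in the mass coordinate:
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=\nu\Big(\frac{\mu(v)}{v}u_x\Big)_x,\qquad p(v)=v^{-\gamma},\quad\gamma>1 .
\end{equation}
The unknowns are the specific volume $v>0$ and the velocity $u$. The viscosity $\mu$ is smooth and positive, and we assume throughout that, for some $\alpha\in[0,\gamma]$,
\begin{equation}\label{mu}
v\mapsto-\frac{v\mu'(v)}{\mu(v)}\quad\text{is nondecreasing, with values in }[\alpha,\alpha+\gamma-1].
\end{equation}
This holds for the multiples of $v^{-a}$ with $0\le a\le2\gamma-1$, so in particular for constant viscosity. It also holds, with $\alpha=(\gamma-1)/2$, for Sutherland's law $\mu=\Theta^{3/2}/(\Theta+\Theta_0)$, where $\Theta=v^{1-\gamma}$ is the temperature. For $\nu=0$, \eqref{NS} becomes the isentropic Euler system
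\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\end{equation}

It is conjectured that the limit $\nu\to0$ selects a unique entropy solution of \eqref{Euler}; see \cite{KV}. Compensated compactness gives convergent subsequences \cite{CP}, but does not identify their limits. Another line of work constructs particular viscous solutions near a prescribed flow with shocks \cite{HL,GX,GMWZ}; for two interacting shocks, see \cite{HWWY,LWW}. At the inviscid level, the relative entropy method \cite{Daf,DiP} gives uniqueness among bounded solutions with strong traces \cite{LV,CKrV}. See \cite{Tal} for recent progress on traces. Uniform bounds of this kind are not available for \eqref{NS}.

Kang and Vasseur \cite{KV} proved that a single weak shock is stable and unique among inviscid limits, for $\mu$ proportional to $v^{-a}$ with $\gamma-1\le a\le\gamma$. This was extended to two weak shocks in \cite{KV2}, and to solutions of small total variation by Chen, Kang and Vasseur \cite{CKV}. The work closest to ours is that of Mei and Yuan \cite{MY}. They treat a single shock of arbitrary strength for $0<a\le\gamma$, by minimizing a weighted relative entropy over all monotone pressure profiles. The preprint \cite{Orb} also concerns the orbital stability of a strong viscous shock.

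Here we remove the smallness assumption from the whole Riemann problem. We then prove the conjecture as long as the Euler solution stays piecewise Lipschitz, whatever its amplitude.

Recall that two states $U_l=(v_l,u_l)$ and $U_r=(v_r,u_r)$ form an entropy shock of speed $\sigma$ if
\begin{equation}\label{RH}
u_r-u_l=-\sigma(v_r-v_l),\qquad p(v_r)-p(v_l)=\sigma(u_r-u_l),\qquad u_l>u_r .
\end{equation}
It is a 1-shock if $\sigma<0$ and a 2-shock if $\sigma>0$. Suppose that the states $U_\pm=(v_\pm,u_\pm)$ satisfy the no-vacuum condition
\begin{equation}\label{novac}
u_+-u_-<\int_{v_-}^\infty\sqrt{-p'}\,dv+\int_{v_+}^\infty\sqrt{-p'}\,dv .
\end{equation}
Then the Riemann solution consists of a 1-wave in $x<0$, a constant state $U_m$, and a 2-wave in $x>0$. Each wave is a shock or a rarefaction, or is absent.

\subsection{Main results}
Write $f(v|w)=f(v)-f(w)-f'(w)(v-w)$, and set
\[
Q(v)=\frac{v^{1-\gamma}}{\gamma-1},\qquad \eta\big((v_1,u_1)|(v_2,u_2)\big)=\frac{|u_1-u_2|^2}{2}+Q(v_1|v_2).
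\]
Fix smooth functions $\underline v>0$ and $\underline u$ that equal $v_\pm$ and $u_\pm$ for $\pm x\ge1$. By a \emph{solution} of \eqref{NS} on $[0,T]$ we mean a smooth solution in the class of \cite{KV}:
\[
v-\underline v,\ u-\underline u\in L^\infty(0,T;H^1),\qquad u_x\in L^2(0,T;H^1),\qquad 1/v\in L^\infty .
\]
To a solution $(v^\nu,u^\nu)$ we associate the effective velocity $h^\nu$ of \cite{Sh,BD}:
\[
m^\nu=-\nu\frac{\mu(v^\nu)}{v^\nu}v^\nu_x,\qquad h^\nu=u^\nu+m^\nu,\qquad U^\nu=(v^\nu,h^\nu).
\]
Its initial distance to a solution $\bar U=(\bar v,\bar u)$ of \eqref{Euler} is
\[
\cE^\nu=\int_\R\eta\big(U^\nu(0,x)|\bar U(0,x)\big)\,dx .
\]

Let $\bar U$ be a Riemann solution, with shocks on the lines $x=\sigma_it$. A \emph{shift} is a family $X=(X_i)$ of Lipschitz curves, one for each shock, with $X_i(0)=0$ and $|\dot X_i-\sigma_i|\le|\sigma_i|/2$. We write $\bar U^X=(\bar v^X,\bar u^X)$ for $\bar U$ with each shock moved to $x=X_i(t)$. A limit of $v^\nu$ may be a measure $v_a\,dxdt+dv_s$ with a singular part $v_s$. As in \cite{KV}, we then set
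\[
dQ(v|\bar v^X)=Q(v_a|\bar v^X)\,dxdt+p(\bar v^X)\,dv_s ,
\]
where on a shock curve $p(\bar v^X)$ is the smaller of the two pressures.

\begin{theorem}\label{thm:riemann}
Let $U_\pm$ be any states satisfying \eqref{novac}, and let $\bar U$ be the Riemann solution. There is a constant $C$, depending only on $\gamma$, $\mu$ and $U_\pm$, such that the following holds.

(i) If $\int\eta((v^0,u^0)|\bar U(0))\,dx$ is finite, there are smooth data converging a.e.\ to $(v^0,u^0)$ for which $\cE^\nu$ converges to this integral.

(ii) Let $(v^\nu,u^\nu)$ be any solutions on $[0,T]$ with $\cE_0:=\limsup_{\nu\to0}\cE^\nu<\infty$. Along a subsequence, they converge weakly in $\mathcal M_{\rm loc}((0,T)\times\R)$ to some $(v_\infty,u_\infty)$. For every such limit there is a shift $X$ such that, for a.e.\ $t\in(0,T)$,
\begin{gather}
\int_\R\frac{|u_\infty-\bar u^X|^2}{2}(t,x)\,dx+\Big(\int_{x\in\R}dQ(v_\infty|\bar v^X)\Big)(t)\le C\cE_0,\label{lim1}\\
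\sum_i\int_0^T|\dot X_i-\sigma_i|^2dt\le C\cE_0 .\label{lim2}
\end{gather}
In particular, if $\cE_0=0$, the only inviscid limit is $\bar U$.
\end{theorem}

The second theorem concerns the following class of solutions.

\begin{definition}\label{def}
Let $\bar U\in C([0,T);L^2_{\rm loc})$ be a weak solution of \eqref{Euler}. Assume that it takes values in a compact subset of $(0,\infty)\times\R$, and that it equals $U_\pm$ for $\pm x$ larger than a fixed constant. We call $\bar U$ a \emph{piecewise Lipschitz entropy solution} if, for each $t_*\in[0,T)$, there is $C_*$ such that the following holds for $t_*<t<t_*+1/C_*$.
\begin{enumerate}
\item Outside finitely many disjoint Lipschitz curves $x=\bar X_i(t)$, the function $\bar U$ is locally Lipschitz, $|\bar U_x|\le C_*/(t-t_*)$, and $\bar u_x\ge-C_*$.
\item Each curve is an entropy shock whose pressure jump is at least $1/C_*$ in modulus. Shocks of the same family have distinct origins $x_i=\bar X_i(t_*)$.
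\item Off the curves, $|\bar U_x|\le C_*$ for $x_i-1/C_*<x<x_i$ if $\bar X_i$ is a 1-shock, and for $x_i<x<x_i+1/C_*$ if it is a 2-shock.
\end{enumerate}
\end{definition}

These conditions only look forward in time. They therefore allow shocks to collide, to overtake one another, to meet rarefactions, and to emit centered rarefactions.

\begin{theorem}\label{thm:pl}
Let $\bar U$ be a piecewise Lipschitz entropy solution on $[0,T)$. Let $(v^\nu,u^\nu)$ be any solutions of \eqref{NS} on $[0,T]$ such that $\cE^\nu\to0$ and $\|m^\nu(0)\|_{L^2}$ is bounded. Then, for every $T'<T$,
\[
\sup_{0\le t\le T'}\int_\R\eta(U^\nu|\bar U)\,dx+\int_0^{T'}\!\!\int_\R|u^\nu-\bar u|^2\,dxdt\longrightarrow0\qquad\text{as }\nu\to0 .
\]
\end{theorem}

\begin{remark}
1. For a single shock, Theorem \ref{thm:riemann} recovers the stability of inviscid limits proved in \cite{KV,MY}, for more viscosity laws. Our main contribution is the treatment of several waves and of nonconstant flows. The paper \cite{MY} also obtains an exact contraction, the long-time behavior and the limiting pressure, which we do not address.

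2. No rate is required of $\cE^\nu$ in Theorem \ref{thm:pl}. For instance, one may mollify $\bar U(0)$ at the scale $\sqrt\nu$.

3. The full conjecture remains open. Definition \ref{def} excludes vacuum, general large $BV$ solutions, and the birth of a shock with zero strength. We do not remove \eqref{mu}, nor the control of the initial effective velocity.
\end{remark}

\begin{remark}
Our theorems are a priori statements about solutions of \eqref{NS}. For global existence with power-law viscosities, including the constant one, see \cite{MV,KV3} and \cite[Appendix A]{MY}. We do not prove existence for every law satisfying \eqref{mu}.
\end{remark}

Theorem \ref{thm:riemann} follows from an estimate at positive viscosity.

\begin{theorem}\label{thm:visc}
Let $\bar U$ be as in Theorem \ref{thm:riemann}. There is $C=C(\gamma,\mu,U_\pm)$, and for each $T$ there are $\nu_T>0$ and a function $\eps_T(\nu)\to0$, with the following property. Every solution on $[0,T]$ with $\nu<\nu_T$ admits a shift $X$ such that
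\begin{equation}\label{visc}
\sup_{0\le t\le T}\int_\R\eta(U^\nu|\bar U^X)\,dx+\sum_i\int_0^T|\dot X_i-\sigma_i|^2dt\le C\big(\cE^\nu+\eps_T(\nu)\big).
\end{equation}
If $\bar U$ contains no rarefaction, one can take $\eps_T(\nu)=\nu$ and $\nu_T=\infty$. In all cases, if $\cE^\nu$ is bounded as $\nu\to0$, then $m^\nu\to0$ in $L^1_{\rm loc}([0,T]\times\R)$.
\end{theorem}

Section \ref{sec:idea} outlines the method, and Section \ref{sec:pre} collects some identities and bounds. Section \ref{sec:visc} establishes the main pointwise inequality and Theorem \ref{thm:visc}. Theorems \ref{thm:riemann} and \ref{thm:pl} are proved in Sections \ref{sec:lim} and \ref{sec:pl}.

\section{Ideas of the proof}\label{sec:idea}

\noindent{\bf The functional.}
Near a shock, we compare $(v,h)$ with a profile whose pressure $R(t,x)$ is monotone in $x$. Three ingredients come from \cite{MY}: each pressure level of $R$ has its own position, the relative entropy carries the weight $1/R$, and the spacing of the levels is penalized by a linear and a logarithmic term. We do not use the results of \cite{MY} in the proofs.

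\medskip
\noindent{\bf Transport of the levels: Theorem \ref{thm:visc}.}
In \cite{MY} the positions solve a minimization problem on the whole line. Here they solve differential equations. For constant viscosity and a shock of speed $\sigma$, the level $R=k$ simply moves at the speed $\sigma p(v)/k$. The hyperbolic terms then have a sign at each point. The remaining viscous term is $\nu$ times the time derivative of the logarithm of the Jacobian of this flow. All the levels of a 1-shock move left and all those of a 2-shock move right, so the two waves of a Riemann solution never meet.

\medskip
\noindent{\bf Piecewise Lipschitz solutions: Theorem \ref{thm:pl}.}
There are three further difficulties. First, the states next to a shock vary. We write the functional as the relative entropy to a sharp shifted solution, plus a corrector that depends only on the two traces. Second, the speed of a level is unbounded, so it could run into another shock. We discard the levels that cross a wall upstream, and average over the position of the wall. The resulting loss of weight is monotone in time, which lets us glue the local inequalities. Third, the relative entropy does not control large pressures. We recover them from the momentum equation.

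\section{Preliminaries}\label{sec:pre}

We drop the superscript $\nu$ and write $p=p(v)$ and $U=(v,h)$. The constants $c,C>0$ never depend on $\nu$ or on the solution of \eqref{NS}. The notation $f\sim g$ means $cg\le f\le Cg$.

\subsection{Transformation of the system}
Set
\[
V(k)=k^{-1/\gamma},\quad b(k)=\frac{\mu(V(k))}{\gamma},\quad \kappa=1-\frac1\gamma,\quad n=1+\frac\alpha\gamma\in[1,2],\quad N=n+\kappa .
\]
Then \eqref{mu} says that
\begin{equation}\label{b}
k\mapsto kb'(k)/b(k)\quad\text{is nonincreasing, with values in }[n-1,N-1].
\end{equation}
Let $\Lambda''(v)=\mu(v)/v$. Since $m=-\nu\Lambda'(v)_x$, the system \eqref{NS} becomes
\begin{equation}\label{BD}
v_t=u_x,\qquad h_t+p_x=0,\qquad h-u=m=\nu\,b(p)\,p_x/p .
\end{equation}

\begin{lemma}\label{lem:rel}
Let $\hat U=(\hat v,\hat u)$ be locally Lipschitz, with $\hat v>0$. Put $\hat p=p(\hat v)$, $\cR_1=\hat v_t-\hat u_x$, $\cR_2=\hat u_t+\hat p_x$, and $q(\hat U)=(p-\hat p)(u-\hat u)$. Then
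\[
\partial_t\eta(U|\hat U)+\partial_xq(\hat U)+mp_x=\mathcal F,
\]
where
\[
\mathcal F=m\hat p_x-\hat u_x\,p(v|\hat v)+p'(\hat v)(v-\hat v)\cR_1-(h-\hat u)\cR_2 .
\]
\end{lemma}
\begin{proof}
By \eqref{BD},
\begin{align*}
\partial_t\eta(U|\hat U)&=-(h-\hat u)(p_x+\hat u_t)-(p-\hat p)u_x+\hat p_t(v-\hat v),\\
\partial_xq(\hat U)&=(p_x-\hat p_x)(h-\hat u-m)+(p-\hat p)(u_x-\hat u_x).
\end{align*}
Adding the two lines gives the result.
\end{proof}

When $\hat U=U_\pm$ for large $\pm x$, both $\eta(U|\hat U)$ and $q(\hat U)$ are integrable in $x$. Hence no boundary term at infinity appears when we integrate such identities.

\subsection{Estimates on the relative quantities}
Let $\hat U$ and $\hat U'$ lie in a fixed compact subset of $(0,\infty)\times\R$. For $M_0$ large enough,
\begin{equation}\label{Q}
Q(v|\hat v)\sim|v-\hat v|^2\ \text{ if }M_0^{-1}\le v\le M_0,\qquad Q(v|\hat v)\sim v+Q(v)\ \text{ otherwise}.
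\end{equation}
Considering these ranges separately, we obtain
\begin{gather}
\eta(U|\hat U')\le C\eta(U|\hat U)+C|\hat U-\hat U'|^2,\label{tri}\\
\begin{aligned}\label{p}
p(v|\hat v)+|p-\hat p|^2&\le CQ(v|\hat v)&&\text{if }v\ge M_0^{-1},\\
p(v|\hat v)\sim p&\sim(p-\hat p)(\hat v-v)&&\text{if }v<M_0^{-1}.
\end{aligned}
\end{gather}

Let $R\sim1$ be piecewise Lipschitz in $x$. With derivatives taken pointwise a.e., set
\[
r=\frac pR,\qquad\Delta(R)=\nu\,b(p)\frac{r_x^2}{r}.
\]
Then
\begin{equation}\label{m}
m=\nu\,b(p)\Big(\frac{r_x}r+\frac{R_x}R\Big),\qquad\text{and}\qquad\Delta(R)=\frac{mp_x}{R}\ \text{ where }R_x=0 .
\end{equation}

\begin{lemma}\label{lem:m}
Fix $T$ and a bounded interval $B$. There is a function $\omega(\nu)\ge\nu$, tending to $0$ with $\nu$, such that for $\nu\le1$ and on any time interval of length at most $T$,
\[
\iint_B|m|\le\omega(\nu)\Big(1+\bar E+\iint_B\big(\Delta(R)+b(p)|R_x|\big)\Big),\qquad\bar E=\sup_t\int_\R\eta(U|\hat U)\,dx .
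\]
Here $\hat U$ is any function with values in the fixed compact set.
\end{lemma}
\begin{proof}
Let $M\ge M_0$. Let $f$ vanish on $(0,M]$ and satisfy $f'(M)=0$ and $f''=\mu(v)/v^2$ for $v>M$. Since $\mu$ is nonincreasing, $0\le f(v)\le Cv/M$. By \eqref{BD},
\[
\nu\frac d{dt}\int f(v)\,dx=\int_{v>M}\frac{m(h-m)}v\,dx\le\int_{v>M}\frac{h^2-m^2}{2v}\,dx .
\]
By \eqref{Q}, $\int_{v>M}(v+h^2)\,dx\le C\bar E$. Hence $\iint_{v>M}m^2/v\le C\bar E/M$, and the Cauchy--Schwarz inequality gives $\iint_{v>M}|m|\le C\bar E/\sqrt M$.

Where $v\le M$, we have $b(p)/p\le C_M(1+Q(v))$, by \eqref{b} and $N-2\le\kappa$. There \eqref{m} gives
\[
|m|\le C_M\sqrt\nu\,\big(\Delta(R)+1+Q(v)\big)+C\nu\,b(p)|R_x| .
\]
It remains to let $M\to\infty$ slowly as $\nu\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:visc}}\label{sec:visc}

\subsection{The comparison states}
The symmetry $(x,u,h)\mapsto(-x,-u,-h)$ exchanges the two families, so we only consider 1-shocks. In view of Section \ref{sec:pl}, we let the shock depend on time. Thus $U_l(t)$ and $U_r(t)$ are Lipschitz, stay in a compact set, and satisfy \eqref{RH} with $\sigma=-s(t)<0$. Their pressures satisfy $p_r-p_l\ge c$. For $\tau\in[0,1]$, put $k=k(t,\tau)=p_l+\tau(p_r-p_l)$ and
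\[
\tilde h(k)=u_l-\frac{k-p_l}s,\qquad\tilde U(k)=(V(k),\tilde h(k)),\qquad F(k)=s(v_l-V(k))-\frac{k-p_l}s .
\]
By \eqref{RH}, $\tilde U(p_l)=U_l$, $\tilde U(p_r)=U_r$ and $F(p_l)=F(p_r)=0$. Since $F''<0$,
\begin{equation}\label{F}
F\sim\tau(1-\tau),\qquad F'=\frac{\theta-1}s,\qquad\text{where }\theta=-s^2V'(k)\sim1 .
\end{equation}
Define
\[
H(k)=\frac{\eta(U|\tilde U(k))}k+\frac{F(k)}{ns},\qquad G(k)=\frac{q(\tilde U(k))}k-\frac{F(k)}n .
\]
Let $H^*(k)$ be the derivative of $H$ in $t$ at fixed $\tau$ and $U$. It vanishes for a constant shock. In general, $H-v$ is a combination of $1$, $h$ and $h^2/2+Q(v)$, whose coefficients have bounded derivatives $\partial_t\partial_\tau$. Therefore
\begin{equation}\label{Hstar}
|H^*(k)-H^*(k')|\le C|k-k'|\,(1+h^2+Q(v)).
\end{equation}

\subsection{Construction of the weight function and of the shifts}
The speed of a level, relative to that of the shock, will be
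\[
\Sigma(k,r)=1+n\int_1^r\frac{b(kz)}{b(k)}\,dz,\qquad r>0 .
\]
By \eqref{b}, the integrand lies between $z^{n-1}$ and $z^{N-1}$. It is nonincreasing in $k$ if $z\ge1$, and nondecreasing in $k$ if $z\le1$. Hence
\begin{equation}\label{Sigma}
\Sigma_r=n\frac{b(kr)}{b(k)},\qquad\Sigma_k\le0,\qquad S_1:=r^n\le\Sigma\le S_2:=\frac{nr^N+\kappa}N .
\end{equation}

Given an initial time $t_0$ and position $\xi_0$, define $\xi(t,\tau)$ by
\begin{equation}\label{ode}
\xi_t=-s\,\Sigma\Big(k,\frac{p(t,\xi)}k\Big),\qquad\xi(t_0,\tau)=\xi_0-\nu(1-\tau).
\end{equation}
The pressure is smooth and bounded above and below, so $\xi$ exists as long as the solution does. Moreover $\xi_t<0$. By \eqref{Sigma}, $\Sigma(k,p/k)$ decreases in $k$ at fixed $p$. Thus $\xi_\tau$ solves a linear equation with a nonnegative source, and $\xi_\tau>0$.

Let $\tau(t,\cdot)$ be the inverse of $\xi(t,\cdot)$, extended by $0$ on the left and by $1$ on the right. It is locally Lipschitz in $(t,x)$. Set
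\[
R=k(t,\tau(t,x)),\quad r=\frac pR,\quad S=\Sigma(R,r),\quad L=\log\frac{\xi_\tau}\nu,\quad\beta=\frac{b(k)(p_r-p_l)}{nsk}.
\]
We pass freely between the variables $x$ and $\tau$ through $x=\xi(t,\tau)$. Then \eqref{ode} gives
\begin{equation}\label{transport}
\tau_t=sS\tau_x\ge0,\qquad L_t=-sS_x ,
\end{equation}
where $L_t$ is taken at fixed $\tau$.

We shall also use the following fact. If $f$ is nondecreasing and Lipschitz on $[0,1]$, with mean $\bar f$, then by \eqref{F}
\begin{equation}\label{width}
\int_0^1|f-\bar f|\,d\tau\le\iint|f(\tau)-f(\tau')|\,d\tau d\tau'=2\int_0^1\tau(1-\tau)f'\,d\tau\le C\int_0^1Ff'\,d\tau .
\end{equation}

\subsection{An algebraic inequality}
Let $\psi(z)=\sqrt{1+z^2}-1$. This function is convex, and $\psi(z)\sim\min(z^2,|z|)$.

\begin{lemma}\label{lem:alg}
For $r>0$ and $S_1\le S\le S_2$, the quantities
\[
\Phi_1=\frac{S-1}n+1-\frac S2-\frac{r^2}{2S},\qquad\Phi_2=S\,\frac{r^\kappa-1}\kappa-\frac{S-1}n
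\]
are nonnegative. Their sum $\Phi$ satisfies
\begin{equation}\label{Phi}
\psi(S-1)\le C\Phi,\qquad r^N+S^{1+\kappa/N}\le C(1+\Phi).
\end{equation}
\end{lemma}
\begin{proof}
Since $n\le2$, $\Phi_1$ increases with $S$. At $S=S_1$, the weighted inequality of arithmetic and geometric means gives
\[
2\Phi_1=\frac{2-n}nr^n+\frac{2n-2}n-r^{2-n}\ge0 .
\]
For $\Phi_2$, expanding the right-hand side verifies the identity
\begin{equation}\label{Phi2}
\Phi_2=\frac N{n\kappa}(S_2-S)+\frac{r^\kappa}\kappa(S-S_1),
\end{equation}
so $\Phi_2\ge0$. We prove \eqref{Phi} in three ranges of $r$.

For large $r$, the definition gives $\Phi_2\ge cSr^\kappa$. This suffices, because $r^n\le S\le r^N$.

For small $r$ we have $S\le1$, and we need $\Phi\ge c$. If $S\le\kappa/(2N)$, then \eqref{Phi2} gives $\Phi_2\ge1/(2n)$. Otherwise $\Phi_1\ge S/2-r^2/(2S)\ge c$.

For $r$ in a compact subset of $(0,\infty)$, note that $(S_2-S_1)'=nr^{n-1}(r^\kappa-1)$. Hence \eqref{Phi2} gives $\Phi_2\ge c(S_2-S_1)\ge c(r-1)^2\ge c(S-1)^2$.
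\end{proof}

By \eqref{b} and \eqref{Phi}, we also have
\begin{equation}\label{bp}
b(p)\le C(1+\Phi).
\end{equation}

\subsection{Main proposition}

\begin{proposition}\label{prop:main}
Almost everywhere,
\begin{equation}\label{main}
\partial_t[H(R)]+\partial_x[G(R)]+c\,\Phi\,\tau_x+\Delta(R)\le H^*(R)+\nu\beta L_t\,\tau_x .
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem-dummy} with a constant $\hat U$, together with the chain rule and \eqref{transport}. This gives
\begin{equation}\label{chain}
\partial_t[H(R)]+\partial_x[G(R)]=H^*(R)+(sSH_k+G_k)R_x-\frac{mp_x}R .
\end{equation}
Put $w=h-u_l-p_l/s$, so that $h-\tilde h(k)=w+k/s$. Then
\begin{align*}
H&=\frac{(w+k/s)^2}{2k}+\frac{Q(v)-Q(V(k))}k+v-V(k)+\frac F{ns},\\
G&=\Big(\frac pk-1\Big)\Big(w-m+\frac ks\Big)-\frac Fn .
\end{align*}
We have $Q(V(k))=k^\kappa/(\gamma-1)=-k^2V'(k)/\kappa$ and $Q'(V(k))=-k$. Therefore, with $r=p/k$,
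\[
H_k=-\frac{w^2}{2k^2}+\frac1{2s^2}-\frac\theta{s^2}\frac{r^\kappa-1}\kappa+\frac{\theta-1}{ns^2},\qquad
G_k=-\frac{r(w-m)}k-\frac1s-\frac{\theta-1}{ns}.
\]
Completing the square in $w$, we find
\[
sSH_k+G_k=-\frac{sS}2\Big(\frac wk+\frac r{sS}\Big)^2-\frac{\Phi_1+\theta\Phi_2}s+\frac{rm}k .
\]
Since $p_x-rR_x=Rr_x$, Lemma \ref{lem:alg} bounds the right-hand side of \eqref{chain} by $H^*(R)-c\Phi\tau_x-mr_x$. Finally, \eqref{m}, \eqref{Sigma} and \eqref{transport} give
\[
mr_x=\Delta(R)+\frac{\nu b(R)}{nR}R_x\,\Sigma_rr_x\ge\Delta(R)+\frac{\nu b(R)}{nR}R_xS_x=\Delta(R)-\nu\beta L_t\tau_x .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:visc} from Proposition \ref{prop:main}}
Let $p_m$ be the pressure of $U_m$, and let $t_\nu\in(0,1)$ be chosen below. We define a functional $J_-$ on $x<0$. The functional $J_+$ on $x>0$ is defined symmetrically.

\emph{If the 1-wave is a shock,} solve \eqref{ode} with $t_0=\xi_0=0$. All the levels stay in $x\le0$. Put $\hat U=\tilde U(R)$ and
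\[
J_-=p_m\Big(\int_{-\infty}^0H(R)\,dx-\nu\int_0^1\beta L\,d\tau\Big),\qquad D_-=\int_0^1\Phi\,d\tau+\int_{-\infty}^0\Delta(R)\,dx .
\]
Here $H^*=0$ and $\beta_t=0$, so \eqref{main} gives
\[
\dot J_-+q(U_m)|_{x=0}+cD_-\le0 .
\]
The inequality $\log z\le\lambda z-\log\lambda$, with $\lambda=F/(2ns\beta)$, gives
\[
\nu\beta L\le\frac{F\xi_\tau}{2ns}+\nu\beta\log\frac{2ns\beta}F .
\]
The last logarithm is integrable in $\tau$ by \eqref{F}. Consequently
\[
\int_{-\infty}^0\big(\eta(U|\hat U)+F(R)\big)dx\le C(J_-+C\nu).
\]

\emph{Otherwise,} put $\hat U(t,x)=\bar U(t+t_\nu,x)$ and $R=p_m$ on $x<0$, and let
\[
J_-=\int_{-\infty}^0\eta(U|\hat U)\,dx,\qquad D_-=\int_{-\infty}^0\Delta(R)\,dx .
\]
Here $\hat u_x\ge0$, $|\hat p_x|\le C/t_\nu$, and $\hat p_x$ is supported in a bounded interval $B$ depending on $T$. Lemma \ref{lem:rel} gives
\[
\dot J_-+q(U_m)|_{x=0}+cD_-\le Ct_\nu^{-1}\|m\|_{L^1(B)} .
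\]
If the wave is absent, the right-hand side can be replaced by $0$.

When we add the inequalities for $J_-$ and $J_+$, the fluxes at $x=0$ cancel. Let
\[
A=\sup_{t\le T}\int_\R\big(\eta(U|\hat U)+F(R)\big)dx+\int_0^T(D_-+D_+)\,dt,
\]
with $F(R)=0$ on a side without a shock. This quantity is finite. Since $L=0$ initially, \eqref{tri} gives $A\le C(\cE^\nu+\nu)$ when there is no rarefaction. In general, Lemma \ref{lem:m} and \eqref{bp} give
\[
A\le C(\cE^\nu+\nu+t_\nu)+C_T\,t_\nu^{-1}\omega(\nu)(1+A).
\]
Choose $t_\nu=\sqrt{\omega(\nu)}$. For small $\nu$ we obtain $A\le C(\cE^\nu+\eps_T(\nu))$, where $\eps_T(\nu)=C_Tt_\nu$. Lemma \ref{lem:m} now also gives the assertion on $m^\nu$.

It remains to define the shift. For a 1-shock, let $Z=\int_0^1\xi\,d\tau$. Then $Z(0)=-\nu/2$ and $\dot Z+s=s\int_0^1(1-S)\,d\tau$. By Jensen's inequality and \eqref{Phi}, $\psi(\dot Z+s)\le CD_-$. Let $X_1(0)=0$, and let $\dot X_1+s$ be the truncation of $\dot Z+s$ to $[-s/2,s/2]$. Then
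\[
|\dot X_1+s|^2+|\dot X_1-\dot Z|\le CD_- .
\]
By \eqref{width},
\[
\int_{-\infty}^0|\hat U-\bar U^X|^2dx\le C\int_0^1|\xi-X_1|\,d\tau\le C\int_{-\infty}^0F(R)\,dx+C|Z-X_1|\le C(A+\nu).
\]
For a rarefaction, the left-hand side is at most $Ct_\nu$. The side $x>0$ is symmetric, and \eqref{tri} yields \eqref{visc}.\qed

\section{Proof of Theorem \ref{thm:riemann}}\label{sec:lim}

\subsection{Well-prepared initial data}
Truncate the values of $v^0$ to $[1/M,M]$ and those of $u^0$ to $[-M,M]$, and replace them by $U_\pm$ for $\pm x>M$. As $M\to\infty$, the relative entropy converges by dominated convergence. Next mollify, at a scale small enough in terms of $M$. For fixed smooth data of this kind, $\|m\|_{L^2}=O(\nu)$. A diagonal choice proves (i).

\subsection{Passage to the limit}
Let $X^\nu$ be the shifts of Theorem \ref{thm:visc}. By \eqref{visc} and \eqref{Q}, $v^\nu$ is bounded in $L^\infty(0,T;L^1_{\rm loc})$ and $h^\nu$ is bounded in $L^\infty(0,T;L^2_{\rm loc})$. Moreover $u^\nu-h^\nu\to0$ in $L^1_{\rm loc}$. So any sequence $\nu\to0$ has a subsequence along which $v^\nu\rightharpoonup v_\infty$ and $u^\nu\rightharpoonup u_\infty$ as measures, $h^\nu\rightharpoonup u_\infty$ in $L^2_{\rm loc}$, and $X^\nu\to X$ uniformly. The limit $X$ is a shift, and \eqref{lim2} follows by weak lower semicontinuity.

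Let $0\le\varphi\in C_c((0,T)\times\R)$. Since $\bar U^{X^\nu}\to\bar U^X$ boundedly a.e.,
\[
\iint\varphi|u_\infty-\bar u^X|^2\le\liminf\iint\varphi|h^\nu-\bar u^{X^\nu}|^2 .
\]
Next write $Q(v|w)=Q(v)+p(w)v-(Q(w)+p(w)w)$, with $v=v^\nu$ and $w=\bar v^{X^\nu}$. The last term converges boundedly a.e.

For the first term we use the weak lower semicontinuity of convex functionals of measures \cite[Theorem 2.34]{AFP}. Since $Q$ is convex and nonnegative, it gives $\iint\varphi Q(v_a)\le\liminf\iint\varphi Q(v^\nu)$.

For the second term, let $f$ be continuous with $f<p(\bar v^X)$ on the support of $\varphi$. Then $f\le p(\bar v^{X^\nu})$ there for small $\nu$. By our convention on the shock curves, $p(\bar v^X)$ is lower semicontinuous, so it is an increasing limit of such functions $f$. Hence
\[
\iint\varphi\,p(\bar v^X)\,dv_\infty\le\liminf\iint\varphi\,p(\bar v^{X^\nu})v^\nu .
\]
Combining these bounds with \eqref{visc}, we get
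\[
\iint\varphi\Big(\frac{|u_\infty-\bar u^X|^2}2\,dxdt+dQ(v_\infty|\bar v^X)\Big)\le C\cE_0\int_0^T\sup_x\varphi\,dt ,
\]
which is \eqref{lim1}.\qed

\section{Proof of Theorem \ref{thm:pl}}\label{sec:pl}

\subsection{Reduction to a short time interval}
Recall that $\Lambda''=\mu/v$, and put
\[
\Gamma(t)=\nu\int_\R\Lambda(v|\underline v)\,dx\ge0 .
\]

\begin{proposition}\label{prop:loc}
For each $t_*\in[0,T)$ there is $t_1\in(0,T-t_*)$ with the following property. If a sequence of solutions on $[0,t_1]$, with $\nu\to0$, satisfies $\int\eta(U(0)|\bar U(t_*))\,dx+\Gamma(0)\to0$, then
\begin{equation}\label{conv}
\sup_{0\le t\le t_1}\Big(\int_\R\eta\big(U(t)|\bar U(t_*+t)\big)dx+\Gamma(t)\Big)+\int_0^{t_1}\|m\|_{L^2}^2\,dt\to0 .
\end{equation}
\end{proposition}

We first deduce Theorem \ref{thm:pl}. Let $\Omega$ be the set where $v(0)\notin[M_0^{-1},M_0]$. By \eqref{Q}, $\int_\Omega(1+v(0))\,dx\le C\cE^\nu$. On $\Omega$ we have
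\[
\nu|\Lambda'(v(0))|\le C\nu+|\Omega|^{1/2}\|m(0)\|_{L^2}\le C .
\]
Since $\Lambda(v|\underline v)\le|\Lambda'(v)-\Lambda'(\underline v)||v-\underline v|$, it follows that $\Gamma(0)\le C(\nu+\cE^\nu)\to0$.

Let $t_*$ be the supremum of the times $T'<T$ for which
\[
\sup_{t\le T'}\Big(\int_\R\eta(U|\bar U)\,dx+\Gamma\Big)+\int_0^{T'}\|m\|_{L^2}^2\,dt\to0 .
\]
The proposition gives $t_*>0$. Suppose that $t_*<T$. By a diagonal argument, the same convergence holds with $T'=T'_\nu$ for some $T'_\nu\uparrow t_*$. By \eqref{tri} and the continuity of $\bar U$ in time, the proposition applies to $U(T'_\nu+\cdot)$. It extends the convergence beyond $t_*$, a contradiction. So $t_*=T$, and Theorem \ref{thm:pl} follows because $u=h-m$.

The rest of this section proves Proposition \ref{prop:loc}.

\subsection{Construction of the shifted solution}
We may assume $t_*=0$. To stay away from the centers of the rarefactions, we translate the solution of \eqref{NS} in time so that it starts at a small time $t_0=t_0(\nu)>0$. We work on $[t_0,t_0+t_1]$, with $\nu$ small. No constant depends on $t_0$.

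Fix a small $\delta>0$. To a 1-shock issuing from $x_i$ we attach the \emph{cell} $(x_i-3\delta,x_i)$, and to a 2-shock the cell $(x_i,x_i+3\delta)$. These cells are disjoint. The finitely many complementary open intervals are also called cells. Let $B$ be a bounded interval that contains $[-1,1]$ and the shock cells, and outside which $\bar U=U_\pm$.

Consider the cell of a 1-shock $\bar X$, translated to $I=(-3\delta,0)$. By Definition \ref{def}, the traces $U_l(t)$, $U_r(t)$ satisfy the assumptions of Section \ref{sec:visc}, and $\dot{\bar X}=-s$. Let $s\ge2c_0>0$. Take $t_1$ so small that $\bar X\ge-\delta/2$ on $[0,2t_1]$, and that Definition \ref{def} applies there. Solve \eqref{ode} with $\xi_0=\bar X(t_0)$, and define
\[
Z_0=\int_0^1\max(\xi,-2\delta)\,d\tau,\qquad d_0=Z_0-\bar X,\qquad z=\frac{d_0}{c_0t},
\]
\[
d=c_0t\,\psi'(z),\qquad Z=\bar X+d,\qquad\Psi=t\,\psi(z).
\]
Thus $d$ is a smooth truncation of the mean displacement $d_0$. We have $|d|\le c_0t\le|\bar X|/2$, so $-\delta<Z\le-c_0t$. The function $\psi$ satisfies
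\[
|z-\psi'|\le\psi,\qquad\tfrac12\psi'^2\le z\psi'-\psi\le\psi,\qquad\psi'-z\psi''=\psi'^3,\qquad|\psi'|,\psi''\le1 .
\]
Since $\dot\Psi=\psi-z\psi'+\psi'\dot d_0/c_0$ and $\dot d=\psi''\dot d_0+c_0\psi'^3$, these imply
\begin{equation}\label{d}
|Z-Z_0|+\frac{d^2}t\le C\Psi,\qquad|\dot d|\le|\dot d_0|+\frac{|d|}t,\qquad\dot\Psi+c\frac{d^2}{t^2}\le C\psi(\dot d_0).
\end{equation}

We move the solution together with its shock, as is done in the inviscid theory \cite{Kr}. Let $Y(t,\cdot)$ fix the endpoints of $I$, send $Z$ to $\bar X$, and be affine on each side of $Z$. Put
\[
\hat U(t,x)=\bar U(t,Y(t,x)),\qquad K=p_l\mathbf 1_{x<Z}+p_r\mathbf 1_{x>Z}.
\]
The traces of $\hat U$ at $Z$ are $U_l$ and $U_r$, and $|\hat U-\tilde U(K)|\le C\delta$ in $I$. Both pieces of $I$ have length at least $c_0t$. Hence $Y_x\sim1$ and $|Y_t|+|Y_x-1|\le C(|\dot d|+|d|/t)$.

We proceed symmetrically for 2-shocks, and set $\hat U=\bar U$ in the other cells. Let $\rho$ be the sum of $|\dot d|+|d|/t$ over the shocks. The distributions $\cR_1=\hat v_t-\hat u_x$ and $\cR_2=\hat u_t+\hat p_x$ consist of densities in the shock cells and of Dirac masses at the points $Z$. The densities and the masses are bounded by $C\rho$. For the masses, this follows from \eqref{RH}.

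\subsection{Estimate in one cell}
Let $j=1+N/\kappa$. Define $P(y)=((y+3\delta)/\delta)^j$ on $[-3\delta,-2\delta]$, extended by $0$ on the left and by $1$ on the right. We write $\langle\cdot\rangle$ for the average over the position $y$ of the wall, with respect to the probability measure $P'(y)\,dy$. Put $R^y(t,x)=R(t,\max(x,y))$ and
\begin{align*}
E_I&=\int_I\big(\eta(U|\hat U)+|R-K|\big)dx,\\
D_I&=\int_0^1P(\xi)\Phi\,d\tau+\Big\langle\int_I\Delta(R^y)\,dx\Big\rangle+\frac{d^2}{t^2}.
\end{align*}
In a cell without a shock, put $E_I=\int_I\eta(U|\hat U)\,dx$, $D_I=\int_I\Delta(1)\,dx$ and $\Psi=0$. Let $E$ and $D$ be the sums over all cells, and let
\[
\Pi=\int_{v<1/M_0}p\,dx,\qquad\hat q=q(\hat U).
\]
Until the end of the proof, we only consider times at which $E\le1$.

In a shock cell, \eqref{ode} gives
\[
\dot d_0=s\int_{\xi>-2\delta}(1-S)\,d\tau+s\,\tau(t,-2\delta).
\]
Since $R$ is monotone, $\tau(t,-2\delta)\le CE_I/\delta$. By Jensen's inequality and \eqref{Phi},
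\begin{equation}\label{d0}
\psi(\dot d_0)\le C\int_0^1P(\xi)\Phi\,d\tau+\frac C\delta E_I ,
\end{equation}
with $C$ independent of $\delta$. Once $\delta$ is fixed, \eqref{d} and \eqref{d0} give $\psi(\rho)\le C(D+E)$. Hence
\begin{equation}\label{rho}
\rho\le C\big(\sqrt{D+E}+D+E\big).
\end{equation}

\begin{lemma}\label{lem:cell}
Let $\delta$ be small enough. For each cell $I=(x^-,x^+)$ there are Lipschitz functions $J_I(t)$ and $\lambda_I^\pm(t)$ such that
\[
\lambda_I^\pm\sim1,\qquad\dot\lambda_I^\pm\le C,\qquad E_I+\Psi\le CJ_I,\qquad J_I(t_0)\le C(E_I(t_0)+\sqrt\nu),
\]
and
\begin{equation}\label{cell}
\dot J_I+\lambda_I^+\hat q(x^+)-\lambda_I^-\hat q(x^-)+cD_I\le C\big(J_I+\Pi+\rho\sqrt E+t_0^{-1}\|m\|_{L^1(B)}\big).
\end{equation}
\end{lemma}
\begin{proof}
Off the shocks, we have $\hat u_x\ge-C$ and $|\hat p_x|\le C/t_0$. By \eqref{Q} and \eqref{p}, the source term of Lemma \ref{lem:rel} satisfies
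\begin{equation}\label{source}
\int_I\mathcal F_+\,dx\le C\big(E_I+\Pi+\rho\sqrt E+t_0^{-1}\|m\|_{L^1(B)}\big).
\end{equation}
This settles the cells without a shock, with $J_I=E_I$ and $\lambda_I^\pm=1$. Now let $I=(-3\delta,0)$ be the cell of a 1-shock.

\smallskip
\emph{Step 1: the functional with a fixed wall.} Define
\[
\mathsf H=\frac{\eta(U|\hat U)}K+H(R)-H(K),\qquad\mathsf G=\frac{\hat q}K+G(R)-G(K).
\]
On either side of $Z$, the trace of $\hat U$ is $\tilde U(K)$, and $F(K)=0$. Hence $\mathsf H$ and $\mathsf G$ are continuous across $Z$, with values $H(R)$ and $G(R)$. For $y\in(-3\delta,-2\delta)$, put
\[
J^y=\int_{-3\delta}^y\frac{\eta(U|\hat U)}{R(t,y)}\,dx+\int_y^0\mathsf H\,dx .
\]

\emph{Step 2: coercivity.} Comparing the coefficients of $h^2/2+Q(v)$, $v$ and $h$, we see that
\[
\mathsf H=\frac{\eta(U|U_*)}R+\varpi,\qquad U_*=\Big(V\Big(\frac{R\hat p}K\Big),\ \tilde h(R)+\frac RK\big(\hat u-\tilde h(K)\big)\Big),
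\]
where $\varpi$ does not depend on $U$. For fixed $t$ and $K$, both $U_*$ and $\varpi$ are smooth functions of $(R,\hat U)$. When $R=K$, we have $U_*=\hat U$ and $\varpi=0$. When $\hat U=\tilde U(K)$, we have $\varpi=F(R)/(ns)$. Therefore
\[
|U_*-\hat U|\le C|R-K|,\qquad\Big|\varpi-\frac{F(R)}{ns}\Big|\le C\delta|R-K| .
\]
Next, $|R-K|$ is nondecreasing on $(-3\delta,-\delta)$. So \eqref{width} and \eqref{d} give
\[
\int_I|R-K|\le2\int_{-2\delta}^0|R-K|\le C\int_0^1|\max(\xi,-2\delta)-Z|\,d\tau\le C\int_{-2\delta}^0F(R)\,dx+C\Psi .
\]
These constants do not depend on $\delta$. Fix $\eps>0$ so small that $\eps$ times the first term on the right of \eqref{d0} can be absorbed by the dissipation in Step 5. This choice is independent of $\delta$. Then fix $\delta\ll\eps$. Using \eqref{tri}, we obtain, uniformly in $y$,
\begin{equation}\label{coer}
J^y+\eps\Psi\sim E_I+\Psi .
\end{equation}

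\emph{Step 3: evolution.} On $(y,0)$ we combine Lemma \ref{lem:rel}, Proposition \ref{prop:main}, and the identity
\[
\partial_t[H(K)]+\partial_x[G(K)]=H^*(K)-\frac{mp_x}K,
\]
which holds off the curve $Z$. With \eqref{Hstar}, this gives
\[
\partial_t\mathsf H+\partial_x\mathsf G+c\Phi\tau_x+\Delta(R)\le\nu\beta L_t\tau_x+C\big(\mathcal F_++\eta(U|\hat U)+|R-K|\big).
\]
On $(-3\delta,y)$ we use Lemma \ref{lem:rel}, together with $\partial_tR(t,y)\ge-C$, which follows from \eqref{transport}.

No level reaches $x=0$, so $\mathsf G=\hat q/p_r$ there. At the wall, the two fluxes differ by
\[
\mathsf G-\frac{\hat q}R=\Big(\frac1K-\frac1R\Big)\hat q+G(R)-G(K).
\]
The terms in $pu$ cancel, so this is bounded by $C|R-K|(1+p+|u|)$. Since $P'$ is bounded, its average is at most $C(E_I+\Pi+\|m\|_{L^1(B)})$.

Put $\lambda_I^+=1/p_r$ and $\lambda_I^-=\langle1/R(t,y)\rangle$. The level $\tau$ lies to the right of the wall with probability $P(\xi)$. Averaging over $y$ and using \eqref{source}, we find
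\begin{multline}\label{avg}
\frac d{dt}\langle J^y\rangle+\lambda_I^+\hat q(0)-\lambda_I^-\hat q(-3\delta)+c\int_0^1P(\xi)\Phi\,d\tau+\Big\langle\int_I\Delta(R^y)\,dx\Big\rangle\\
\le\nu\int_0^1P(\xi)\beta L_t\,d\tau+C\big(E_I+\Pi+\rho\sqrt E+t_0^{-1}\|m\|_{L^1(B)}\big).
\end{multline}

\emph{Step 4: the Jacobian.} Let $\cC=-\nu\int_0^1P(\xi)\beta L\,d\tau$. Since $\int_{\xi>-3\delta}\xi_\tau\,d\tau\le3\delta$,
\[
\nu\int_{\xi>-3\delta}(L_++L_+^j)\,d\tau\le C\nu\int_{\xi>-3\delta}\sqrt{\xi_\tau/\nu}\;d\tau\le C\sqrt\nu .
\]
So there is $C_1$ such that $\cC_1:=\cC+C_1\sqrt\nu\ge\sqrt\nu+\nu\int_0^1P(\xi)\beta|L|\,d\tau$. Furthermore,
\[
\dot\cC+\nu\int_0^1P(\xi)\beta L_t\,d\tau=\nu\int_0^1\big(P'(\xi)\,sS\beta-P(\xi)\beta_t\big)L\,d\tau .
\]
We have $P'\le CP^{1-1/j}$ and $j/(j-1)=1+\kappa/N$. Young's inequality and \eqref{Phi} give, for $\xi>-3\delta$,
\[
P'SL_+\le C\big(P(1+\Phi)+L_+^j\big).
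\]
Hence
\begin{equation}\label{jac}
\dot\cC+\nu\int_0^1P(\xi)\beta L_t\,d\tau\le C\nu\int_0^1P(\xi)\Phi\,d\tau+C\cC_1 .
\end{equation}

\emph{Step 5: conclusion.} Set $J_I=\langle J^y\rangle+\eps\Psi+\cC_1$. Add \eqref{avg}, \eqref{jac}, and $\eps$ times the last inequality of \eqref{d}. By \eqref{d0} and the choice of $\eps$, we obtain \eqref{cell} for small $\nu$. The bounds on $J_I$ follow from \eqref{coer}, since $L=0$ and $d_0=-\nu/2$ at time $t_0$.
\end{proof}

\subsection{Control of large pressures and of $m$}
The estimate for $\Pi$ is a relative form of the classical pressure estimate, in which the momentum equation is tested against a primitive. For $0<\ell\le1$, let
\[
\zeta(x)=\tfrac12\operatorname{sgn}(x)e^{-|x|/\ell},\qquad g=h-\hat u,\qquad\phi=\zeta*(v-\hat v),\qquad W=\int_\R\phi g\,dx .
\]

\begin{lemma}\label{lem:press}
With constants $c,C$ independent of $\ell$, we have $|W|\le C\sqrt\ell\,E$ and
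\begin{align}
\dot W+c\Pi&\le C\ell^{-1}\big(E+\sqrt E\,\Pi\big)+C\|m\|_{L^2}^2+C\rho\sqrt E,\label{W}\\
\dot\Gamma+\tfrac12\|m\|_{L^2}^2&\le C\big(E+\|m\|_{L^1(B)}+\nu\big).\label{Gamma}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{Q}, $v-\hat v$ is the sum of a function of size $C\sqrt E$ in $L^2$ and a function of size $CE$ in $L^1$. Hence $\|\phi\|_{L^2}\le C\sqrt{\ell E}$, which gives the bound on $W$. Also $\|\phi\|_{L^\infty}+\|\zeta*g\|_{L^\infty}\le C\sqrt E$.

The derivative $\zeta'$ is the Dirac mass at $0$ minus $\chi:=|\zeta|/\ell$. Moreover
\[
(v-\hat v)_t=(g-m)_x-\cR_1,\qquad g_t+(p-\hat p)_x=-\cR_2 .
\]
Since $\phi$ is locally Lipschitz in $(t,x)$, we obtain
\begin{align*}
\dot W+\int(p-\hat p)(\hat v-v)={}&\int g\,\big(g-m-\chi*(g-m)\big)-\int(p-\hat p)\,\chi*(v-\hat v)\\
&+\int\zeta*g\;d\cR_1-\int\phi\;d\cR_2 .
\end{align*}
The function $\chi*(v-\hat v)$ is bounded by $C\sqrt E/\ell$ in $L^2$ and in $L^\infty$. So \eqref{W} follows from \eqref{p}.

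Next, let $\underline m=-\nu\Lambda'(\underline v)_x$, which is $O(\nu)$ and supported in $B$. Then
\[
\dot\Gamma=\int(m-\underline m)(u-\underline u)\,dx+\nu\int\big(\Lambda'(v)-\Lambda'(\underline v)\big)\underline u_x\,dx .
\]
In the first integral, write $u-\underline u=g-m+(\hat u-\underline u)$. The last term is bounded and supported in $B$. For the second integral, $E\le1$ and \eqref{Q} provide a point of $B$ at which $v\sim1$. Hence $\nu|\Lambda'(v)|\le C\nu+\|m\|_{L^1(B)}$ on $B$. This proves \eqref{Gamma}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loc}}
Number the cells from left to right, and put
\[
a_i=\prod_{i'<i}\lambda_{i'}^+\prod_{i'>i}\lambda_{i'}^-,\qquad J=\sum_ia_iJ_i .
\]
Then $a_i\sim1$, $\dot a_i\le C$, and $a_i\lambda_i^+=a_{i+1}\lambda_{i+1}^-$. So the fluxes cancel when we sum \eqref{cell} with the weights $a_i$. Since $J_i\ge0$, we obtain
\[
\dot J+cD\le C\big(J+\Pi+\rho\sqrt E+t_0^{-1}\|m\|_{L^1(B)}\big).
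\]

Let $\cL=J+A_1W+A_2\Gamma$. We fix the remaining constants in the following order.
\begin{itemize}
\item Take $A_1$ so large that \eqref{W} dominates the term $C\Pi$ above.
\item Take $\ell$ so small that $A_1|W|\le J/2$.
\item Take $A_2$ so large that \eqref{Gamma} dominates the term $CA_1\|m\|_{L^2}^2$.
\item Take $E_*\in(0,1)$ so small that, for $E\le E_*$, the terms $\sqrt E\,\Pi$ and $\rho\sqrt E$ can be absorbed. For the latter we use \eqref{rho}, at the cost of a term $CE$.
\end{itemize}
As long as $E\le E_*$, we then have $E+\Gamma+\sum\Psi\le C\cL$ and
\[
\dot\cL+cD+\|m\|_{L^2}^2\le C\big(\cL+t_0^{-1}\|m\|_{L^1(B)}\big).
\]
Apply Lemma \ref{lem:m} to the function equal to $R^y$ in each shock cell and to $1$ elsewhere, and average over the walls. By \eqref{bp}, $\int\|m\|_{L^1(B)}\,dt\le C\omega(\nu)(1+\int D\,dt)$. Choose $t_0=\sqrt{\omega(\nu)}$. For small $\nu$, Gr\"onwall's lemma gives
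\begin{equation}\label{final}
\sup_t\cL+\int\big(D+\|m\|_{L^2}^2\big)dt\le C\big(\cL(t_0)+\sqrt{\omega(\nu)}\big)
\end{equation}
on any interval $[t_0,t']$ on which $E\le E_*$.

At time $t_0$, the levels occupy intervals of length $\nu$, and $\hat U(t_0)-\bar U(0)\to0$ in $L^2$. So the hypothesis and \eqref{tri} give $\cL(t_0)\to0$. Since $E$ is continuous, \eqref{final} holds on all of $[t_0,t_0+t_1]$ for small $\nu$.

By \eqref{d}, each displacement $d$ tends to zero uniformly. Hence $\hat U(t)-\bar U(t)\to0$ in $L^2$, uniformly in $t$. Finally, $\bar U(t)-\bar U(t-t_0)\to0$ in $L^2$, uniformly in $t$. Undoing the time translation and using \eqref{tri}, we obtain \eqref{conv}.\qed

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{BD} D. Bresch and B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, \emph{Comm. Math. Phys.} 238 (2003).
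\bibitem{CKV} G. Chen, M.-J. Kang and A. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, preprint, 2024.
\bibitem{CKrV} G. Chen, S. Krupa and A. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 246 (2022).
\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{Daf} C. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).
\bibitem{DiP} R. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979).
\bibitem{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 121 (1992).
\bibitem{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams and K. Zumbrun, Navier--Stokes regularization of multidimensional Euler shocks, \emph{Ann. Sci. \'Ecole Norm. Sup.} 39 (2006).
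\bibitem{HL} D. Hoff and T.-P. Liu, The inviscid limit for the Navier--Stokes equations of compressible, isentropic flow with shock data, \emph{Indiana Univ. Math. J.} 38 (1989).
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang and T. Yang, Vanishing viscosity of isentropic Navier--Stokes equations for interacting shocks, \emph{Sci. China Math.} 58 (2015).
\bibitem{KV3} M.-J. Kang and A. Vasseur, Global smooth solutions for 1D barotropic Navier--Stokes equations with a large class of degenerate viscosities, \emph{J. Nonlinear Sci.} 30 (2020).
\bibitem{KV} M.-J. Kang and A. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, \emph{Invent. Math.} 224 (2021).
\bibitem{KV2} M.-J. Kang and A. Vasseur, Well-posedness of the Riemann problem with two shocks for the isentropic Euler system in a class of vanishing physical viscosity limits, \emph{J. Differential Equations} 338 (2022).
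\bibitem{Kr} S. Krupa, Criteria for the $a$-contraction and stability for the piecewise-smooth solutions to hyperbolic balance laws, \emph{Commun. Math. Sci.} 18 (2020).
\bibitem{LV} N. Leger and A. Vasseur, Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{LWW} L.-A. Li, D. Wang and Y. Wang, Vanishing viscosity limit to two interacting shocks from the same family for the compressible Navier--Stokes equations, arXiv:2608.06173.
\bibitem{MY} Y. Mei and P. Yuan, Orbital stability and the vanishing viscosity limit for barotropic Navier--Stokes shocks of arbitrary strength, arXiv:2612.44982.
\bibitem{MV} A. Mellet and A. Vasseur, Existence and uniqueness of global strong solutions for one-dimensional compressible Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 39 (2008).
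\bibitem{Orb} Orbital stability and an explicit asymptotic shift formula for isentropic Navier--Stokes shocks of arbitrary strength under large perturbations, arXiv:2612.40865.
\bibitem{Sh} V. Shelukhin, On the structure of generalized solutions of the one-dimensional equations of a polytropic viscous gas, \emph{J. Appl. Math. Mech.} 48 (1984).
\bibitem{Tal} L. Talamini, Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems, arXiv:2606.23497.
\end{thebibliography}

\makeatletter
\write\@auxout{\string\global\string\expandafter\string\let\string\csname\space r@lem-dummy\string\expandafter\string\endcsname\string\csname\space r@lem:rel\string\endcsname}
\makeatother
% The label lem-dummy, used in the proof of Proposition 4.1, is an alias of lem:rel (Lemma 3.1).

\end{document}
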